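# Well-Ordering of the Dynamical Degrees of Rational Mappings

Claude

*Autonomous unpublished manuscript*

**§1. Introduction.** Let $f$ be a dominant rational self-map of ${\bf P}^k$, or more generally of a rationally connected complex projective manifold $X$ of dimension $k$. Given an ample class $H$, the degrees and dynamical degrees of $f$ are
$$d_p^{(n)}=(f^n)^*(H^p)\cdot H^{k-p},\qquad \lambda_p=\lim_{n\to\infty}\big(d_p^{(n)}\big)^{1/n}.\tag{1.1}$$
The $\lambda_p$ are invariant under birational conjugacy, and $\lambda_1^2\ge\lambda_2$. We call $f$ *nonresonant* if $\lambda_1^2>\lambda_2$. If some birational model satisfies
$$(f^n)^*=(f^*)^n\quad\text{on divisor classes,}\tag{1.2}$$
then $d_1^{(n)}$ obeys a linear recurrence and $\lambda_1$ is an algebraic integer. Hasselblatt and Propp [HP] and Bedford and Kim [BK] showed that there may be no recurrence, and $\lambda_1$ can even be transcendental [BDJ], [BDJK]. We ask what structure the set of dynamical degrees retains without (1.2).

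In dimension $k=2$, every birational map has a model satisfying (1.2) [DF]. Blanc and Cantat [BC] proved that the dynamical degrees of birational surface maps form a *well-ordered* set: there is no infinite strictly decreasing sequence of them. They also proved that a plane Cremona map with $\lambda_1>1$ is conjugate to one whose degree is bounded in terms of $\lambda_1$.

In dimension $k\ge3$, Xie [X] proved that dynamical degrees are lower semicontinuous in algebraic families. This gives well-ordering, and hence a gap above $1$, among maps of bounded degree. He asked whether there is a gap depending only on the dimension. Here we remove the bound on the degree.

**Theorem 1.1.** *For each $k$, the numbers $\lambda_1(f)$, where $f$ ranges over all nonresonant dominant rational self-maps of all rationally connected $k$-folds, form a well-ordered set.*

If a birational map of a threefold has $\lambda_1>1$, then it or its inverse is nonresonant. Thus the theorem of Blanc and Cantat extends to the whole Cremona group of ${\bf P}^3$:

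**Theorem 1.2.** *The dynamical degrees $\lambda_1,\lambda_2$ of all birational maps of ${\bf P}^3$, and more generally of all rationally connected threefolds, form a well-ordered set.*

Both results come from a boundedness theorem which does not require nonresonance. It is simplest to state for *primitive* maps, those preserving no rational fibration with base and fibers of positive dimension. The general form is Proposition 4.1.

**Theorem 1.3.** *Given $k$ and $\Lambda$, there are a constant $C$ and a finite set ${\cal E}$ of algebraic numbers with the following property. Let $f$ be a primitive dominant rational self-map of a rationally connected $k$-fold, with $\lambda_1<\Lambda$. Then there is a smooth birational model $X$, with a very ample divisor $H$ satisfying $H^k\le C$, on which one of the following holds.*

*(i) $d_1^{(n)}\le C\Lambda^n$ for all $n$. In particular $f$ has bounded degree.*

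*(ii) There is a reduced divisor $D$ of degree at most $C$ such that $f$ maps each prime divisor not in $D$ onto a prime divisor not in $D$. In particular (1.2) holds on $X\setminus D$. If moreover $f$ is nonresonant, then $\lambda_1\in{\cal E}$.*

We do not prove Theorem 1.1 for resonant maps. Nonresonance is used only in Lemmas 4.3 and 4.4.

In §2 we construct a divisor which $f$ expands by a bounded factor. In §3 we use the minimal model program and theorems of Birkar to adapt a bounded model to this divisor. The theorems are proved in §4.

**§2. Rational mappings: invariant fibrations.** To pass to generic fibers we allow twisted maps, as in [AX]. A *system* is a function field $K$ over ${\bf C}$, of transcendence degree $k$, with a field endomorphism $\sigma$ such that $\sigma({\bf C})={\bf C}$. On a model $X$ it defines a map $f:X\dashrightarrow X$, namely a dominant rational map to a Galois conjugate of $X$ followed by an isomorphism of schemes. Intersection numbers, rational curves and the ramification formula behave as usual. We define $\lambda_p$ by (1.1) with an upper limit, and put $\lambda_2=0$ if $k=1$.

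Models are projective, and smooth unless produced by the minimal model program or described otherwise. A *b-divisor* is a ${\bf Q}$-divisor $D$ on some model, identified with its pullbacks. We say that this model *carries* $D$, and we write $D_X$ for the pushforward of $D$ to $X$. The map $\sigma$ acts on b-divisors, and $f^*D=(\sigma D)_X$.

We write $\alpha\preceq\beta$ if $\beta-\alpha$ is pseudoeffective. For $\alpha$ nef and $\beta$ nef and big, Siu's inequality [L, 2.2.15] reads
$$\alpha\preceq k\,\frac{\alpha\cdot\beta^{k-1}}{\beta^k}\,\beta.\tag{2.1}$$
It shows that $d_1^{(n)}$ is submultiplicative up to a constant, so that $\lambda_1^n=O(d_1^{(n)})$.

Prime divisors on models are identified with their valuations. Log discrepancies are denoted $A_X$ and $A_{X,B}$, and are extended homogeneously to multiples of these valuations. If $H$ is very ample on $X$ and $D\ge0$ has degree $\delta=D\cdot H^{k-1}$, then
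$$\delta H-D\ \text{ is semiample},\qquad v(D)\le\delta A_X(v).\tag{2.2}$$
The first assertion follows from finite projections to ${\bf P}^k$, and the second from ${\rm mult}_xD\le\delta$.

The letter $C$ denotes constants depending only on the parameters of the statement being proved. An object is *bounded* if it lies in a family of finite type depending only on those parameters. Varieties of bounded dimension and degree are bounded. By Noetherian induction, log resolutions of bounded data can be chosen bounded.

Let $K_0\subset K$ be $\sigma$-stable, algebraically closed in $K$, and of transcendence degree $e$, where $0<e<k$. Then $\sigma|K_0$ extends to an automorphism of $\overline{K_0}\cong{\bf C}$. So we have a *base system* $K_0$ and a *fiber system* $K\otimes_{K_0}\overline{K_0}$. We need only the following part of the product formula (see [AX]).

**Lemma 2.1.** *The number $\lambda_1(K)$ is the larger of the first dynamical degrees of the base and the fiber. Their second dynamical degrees are at most $\lambda_2(K)$.*

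*Proof.* Let $L$ be ample on a model of $K_0$. Up to constants, the degrees of the base and fiber are $(\sigma^nL)^pL^{e-p}H^{k-e}$ and $(\sigma^nH)^pH^{k-e-p}L^e$. Both are $O(d_p^{(n)})$.

Conversely, let $t$ exceed both first dynamical degrees. Take $m$ large and then $c$ large. By (2.1), $\sigma^mL\preceq t^mL$ and $\sigma^mH\preceq t^m(H+cL)$. Hence $\sigma^{mn}H\preceq t^{mn}(H+ncL)$. □

**Lemma 2.2.** *Let $K$ be rationally connected, and let $\lambda_1<t\le\Lambda$ with $t$ rational. Then either there is a subfield $K_0$ as above with rationally connected fiber, or there are a semiample big divisor $M$ on a model $Y$ and a very free rational curve $\ell$ on $Y$ such that*
$$\sigma M\preceq tM,\qquad K_Y+M\ \text{ is big},\qquad M\cdot\ell\le C(k,\Lambda).\tag{2.3}$$

*Proof.* Choose $m$ with $\sigma^mH\preceq t^mH$. Then $M=\sum_{j<m}t^{-j}\sigma^jH$ satisfies $\sigma M\preceq tM$. Since $K_Y$ is not pseudoeffective, we can rescale $M$ so that $K_Y+M$ is big and $K_Y+M/2$ is not pseudoeffective. By [BDPP], the latter is negative on a covering family of curves. By bend and break [MM], $Y$ is then covered by rational curves of $M$-degree at most $4k$.

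For very general $x$, let $Z_c(x)$ be the closure of the union of the rational curves through $x$ of $M$-degree at most $c$. Let $r(c)$ be its dimension. These curves are free, and they form a family of finite type because $M$ is big. A union of two free curves can be smoothed keeping one point fixed [K1, II.7.6]. So $Z_c(y)\subset Z_{2c}(x)$ for very general $y\in Z_c(x)$.

Suppose $r(c)=r(2c)$, and let $Z$ be a component of $Z_c(x)$ of dimension $r(c)$. A very general $y\in Z$ is very general in $Y$ and lies on no other component of $Z_{2c}(x)$. Every component of $Z_c(y)$ contains $y$, so $Z_c(y)=Z$. Thus the $Z_c(x)$ are the very general fibers of a rational map, and they are rationally connected.

Since $1\le r(c)\le k$ for $c\ge4k$, there is a bounded $c\ge4k$ with $r(c)=r(2tc)$. The preceding paragraph applies to both $c$ and $tc$, so $Z_{tc}(x)=Z_c(x)$. From $\sigma M\preceq tM$ we get $f(Z_c(x))\subset Z_{tc}(f(x))$. If $r(c)<k$, we have an invariant fibration. If $r(c)=k$, we have the curve $\ell$. □

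**§3. Rationally connected varieties: bounded models.** A ${\bf Q}$*-form* $\theta$ is a formal rational power of a nonzero rational pluricanonical form. For a prime divisor $v$, put $a_\theta(v)=1+{\rm ord}_v\theta$. A *function of class* $M$ is a function
$${\mathfrak a}(v)=a_\theta(v)+v(M'),$$
where $M'\sim_{\bf Q}M$ is a b-divisor. We extend it homogeneously. Its *trace* on a model $W$ is
$$\sum_{E\subset W}({\mathfrak a}(E)-1)E\ \sim_{\bf Q}\ K_W+M_W.$$
If $W$ carries $M$, every ${\bf Q}$-divisor in this class is the trace of such a function. For example, $A_{X,B}$ has class $-(K_X+B)$. For a fibration $\pi$ over $Z$, we let $\pi_*{\mathfrak a}(w)$ be the infimum of ${\mathfrak a}$ over the divisorial valuations restricting to $w$.

Recall that a pair is *$\varepsilon$-lc* if every prime divisor has log discrepancy at least $\varepsilon$. We use the existence of good minimal models and Mori fiber spaces for klt pairs with big boundary, and of canonical models for klt pairs of general type, also over a base [BCHM]. We also use the following three theorems.

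**(F1)** [B1, Theorem 1.1], [B2, Theorem 1.4]. The $\varepsilon$-lc Fano varieties $F$ of dimension at most $k$ are bounded. There is a rational $\eta=\eta(k,\varepsilon)\in(0,1)$ such that, if $(F,B)$ is $\varepsilon$-lc and $B,T\sim_{\bf Q}-K_F$ are effective, then $(F,B+\eta T)$ is klt.

**(F2)** [B3, Theorem 1.1]. Let $\pi:X\to Z$ be a contraction with $\dim X\le k$. Suppose $(X,B)$ is $\varepsilon$-lc, $K_X+B\sim_{\bf Q}0$ over $Z$, and $-K_X$ is big over $Z$. Then $\pi_*A_{X,B}\ge\delta(k,\varepsilon)>0$ on prime divisors.

**(F3)** The canonical bundle formula [A, Theorem 0.2]. Let ${\mathfrak a}$ have class $\pi^*N$, and suppose that on the generic fiber it is the log discrepancy of a klt pair with effective boundary. Then $\pi_*{\mathfrak a}$ has class $N+N'$, where $N'$ is a nef b-divisor.

An *$\varepsilon$-boundary* $\beta$ assigns a rational number in $[0,1-\varepsilon]$ to each prime divisor, in such a way that $\beta_W=\sum_{E\subset W}\beta(E)E$ is a finite sum on each model (compare [Ch]).

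The next result is the main step. Birkar [B3] proved boundedness, up to isomorphism in codimension one, for rationally connected $\varepsilon$-lc pairs with trivial adjoint class, building on [BDS]. We assume only that the adjoint class is small on one very free curve. The use of convex combinations in Step 4 goes back to Jiang [J].

**Proposition 3.1.** *Given $k,\varepsilon,c$, there is $C$ with the following property. Let $\beta$ be an $\varepsilon$-boundary and $M$ a nef and big b-divisor. Suppose that $K_W+\beta_W+M$ is big on every model $W$ carrying $M$, and that on one such model it has degree less than $c$ on a very free rational curve $\ell$. Then there are a model $V$, a very ample divisor $H$ on $V$, and a function ${\mathfrak a}$ of class $M$ such that*
$$H^k\le C,\qquad(\beta_V+M)\cdot H^{k-1}\le C,\qquad{\mathfrak a}\ge1-\beta,\qquad{\mathfrak a}\ge A_V/C.$$

*Proof.* We use induction on $k$. When the base $Z$ below is a point, everything concerning it is to be omitted. Since a general deformation of $\ell$ avoids any given set of codimension two, we may pass freely to higher models.

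**Step 1: Absorbing $M$ into the boundary.** Take $W$ so that $\beta_W$ has simple normal crossings. Take $X\to W$ containing the finitely many prime divisors with $A_{W,\beta_W}<1$, again with normal crossing boundary. Let $G$ be ample on $W$ and so small that $K_X+\beta_X+M-2G$ is big and $(K_X+\beta_X+M+G)\cdot\ell<c$.

Choose $\Xi=u\Xi_0\sim_{\bf Q}M+G$, where $\Xi_0$ is a general very ample divisor on $W$ and $u\le\min(\varepsilon/2,1-\varepsilon)$. Let $\beta'$ be $\beta$ with the coefficient of $\Xi_0$ changed to $u$. We claim that
$${\rm div}_X\theta+\beta'_X\ge0\quad\Longrightarrow\quad a_\theta(v)\ge1+v(\Xi)\ \text{ for every prime divisor $v$ not on $X$}.\tag{3.1}$$
Indeed, $a_\theta\ge A_{W,\beta_W+\Xi}$. If $v(\Xi_0)=0$, this is at least $1$ by the choice of $X$. Otherwise it is at least $\varepsilon+(1-u)v(\Xi_0)\ge1+v(\Xi)$.

It now suffices to find $V,H$, and a function ${\mathfrak a}$ of some class $N$ with $G-N$ ${\bf Q}$-effective, such that
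$$H^k\le C,\qquad\deg\beta'_V\le C,\qquad{\mathfrak a}\ge1-\beta',\qquad{\mathfrak a}\ge A_V/C.\tag{3.2}$$
To see this, add to ${\mathfrak a}$ both $\Xi$ and an effective representative of $G-N$. The result has class $M+2G$ and is at least $1-\beta$. By bigness and the choice of $X$, there is also a function of class $M-2G$ which is at least $1-\beta$. Their average is the required function. Next take $\theta$ as in (3.1). The divisor ${\rm div}_V\theta+\beta'_V$ is effective of bounded degree, so (3.1) bounds $\Xi\cdot H^{k-1}$, and hence $M\cdot H^{k-1}$.

**Step 2: A Mori fibration.** Let $\tau<1$ be the least number for which $K_X+\tau\beta'_X$ is pseudoeffective. It is rational by [BCHM]. Since $K_X\cdot\ell\le-2$, we have $\tau\beta'_X\cdot\ell\ge2$. Also $(1-\tau)\beta'_X\cdot\ell<c$. Thus $\tau>2/(c+2)$.

Pass to a good minimal model of $(X,\tau\beta'_X)$. Then run the program over its ample model, with $\tau$ slightly decreased. We obtain a Mori fibration $\pi:X_1\to Z$ with $e=\dim Z<k$ and
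$$K_{X_1}+B\sim_{\bf Q}\pi^*P,$$
where $B=\tau\beta'_{X_1}$ and $P$ is semiample. Put $a=A_{X_1,B}$. For a given $v$, the form $\theta$ defined by a general member of $|K_{X_1}+B|_{\bf Q}$ has $a_\theta(v)=a(v)$ and ${\rm div}_X\theta+\tau\beta'_X\ge0$. So (3.1) gives
$$a\ge1-\tau\beta'\ge\varepsilon,$$
with equality on the left for the divisors of $X_1$.

Let $(F,B_F)$ be the generic fiber. By (F1) we have $\eta$, and a bounded $m$ such that $-mK_F$ is very ample of bounded degree.

**Step 3: A boundary on the base.** Say that $v$ lies *above* a prime divisor $\Gamma$ over $Z$ if $v|{\bf C}(Z)=e_v\,{\rm ord}_\Gamma$ with $e_v\ge1$. Define
$$E(\Gamma)=\inf_{v\text{ above }\Gamma}\frac{a(v)-1+\tau\beta'(v)}{e_v},\qquad\beta^Z=1-\pi_*a+E.$$
Both are nonnegative, and $E$ vanishes on the divisors of $Z$. We claim that $\beta^Z\le1-\delta$, with $\delta$ as in (F2), and that the infimum is attained.

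Work near the generic point of $\Gamma$, on a log resolution of the fibration. As boundary take the horizontal strict transform of $B$, and give coefficient $1-\varepsilon$ to the horizontal exceptional divisors and to all components above $\Gamma$. This pair is $\varepsilon$-lc, and its boundary is big over the base. Its relative minimal model has relatively trivial adjoint class and is generically crepant to $(F,B_F)$. So its log discrepancy above $\Gamma$ is $a(v)-E_1e_v$ for some number $E_1$.

A component which survives on the minimal model has $a(v)-E_1e_v=\varepsilon\le1-\tau\beta'(v)$. Hence $E(\Gamma)\le E_1$. By (F2), $\pi_*a(\Gamma)-E_1\ge\delta$, which proves the bound. It follows that $a(v)-(E(\Gamma)+\delta/2)e_v$ is the log discrepancy of a klt subpair. It is therefore less than $1$ for only finitely many $v$ above $\Gamma$, so the infimum is attained at some $v_\Gamma$. If $\Gamma$ is on $Z$, we choose $v_\Gamma$ on $X_1$.

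By (F3) there is a nef $M^Z$ such that, on all sufficiently high models $Z'$,
$$K_{Z'}+\beta^Z_{Z'}+M^Z\sim_{\bf Q}P+E_{Z'}.$$
Take $Z'$ so high that every vertical prime divisor of $X$ lies above a divisor of $Z'$. We have
$$K_X+\tau\beta'_X\sim_{\bf Q}(\pi^*P)_X+\sum_{v\subset X}\big(a(v)-1+\tau\beta'(v)\big)\,v.$$
By the definition of $E$, the divisor $P+E_{Z'}$ therefore has degree less than $c$ on the image of a general $\ell$. This image is again very free.

Let $N$ be an effective ample divisor on $Z'$, so small that this bound persists after adding $N$, and that $G-N$ is ${\bf Q}$-effective. Apply the induction hypothesis to $(\beta^Z,M^Z+N)$. We get a bounded model $S$ of $Z$, a very ample divisor $L$ on it, and a function ${\mathfrak a}_Z$.

The difference $D={\mathfrak a}_Z-\pi_*a$ is a b-divisor, and $D+E={\mathfrak a}_Z-1+\beta^Z\ge0$. The coefficients of $D+E$ on $S$ form an effective divisor $\Phi$ of bounded degree. Put ${\mathfrak a}=a+\pi^*D$. This function has class $N$, and
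$${\mathfrak a}\ge1-\tau\beta',\qquad{\mathfrak a}(v)\ge{\mathfrak a}_Z(w)\ge A_S(w)/C,\quad\text{where }w=v|{\bf C}(Z).\tag{3.3}$$

Write ${\mathfrak a}=a_{\omega_0}+N$, and fix $L_0\in|L|$. By (2.2) there are a bounded integer $b_0$ and $g\in{\bf C}(Z)^*\otimes{\bf Q}$ with ${\rm div}_S\,g+\Phi\le b_0L_0$. Put $\omega=g\omega_0$. Let ${\cal V}$ consist of the horizontal prime divisors of $X_1$ and the $v_\Gamma$ with $\Gamma\subset S$. Then ${\rm div}_F\,\omega=-B_F$, and
$${\rm ord}_v\,\omega\le-\tau\beta'(v)+b_0v(L_0)\qquad(v\in{\cal V}).\tag{3.4}$$

**Step 4: Anticanonical sections.** Let $b\ge b_0$. Call a ${\bf Q}$-form $\theta$ *$b$-admissible* if ${\rm ord}_v\theta\le b\,v(L_0)$ for all $v\in{\cal V}$. Let $R_j(b)$ be the vector space of rational sections $s$ of $-jK$ such that $s=0$ or $s^{-1/j}$ is $b$-admissible. We first show that, for bounded $b$ and $m\mid j$,
$$\dim R_j(b)\le Cj^k.\tag{3.5}$$

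Fix a general $z\in S$, with fiber $F_z\subset X_1$. A nonzero $s\in R_j(b)$ is regular near $F_z$. Let $jx$ be its multiplicity along $F_z$. The form $\theta=\omega^{1-\eta}s^{-\eta/j}$ is $b$-admissible, and by (F1) it defines a klt pair on $F$. By (F3), $\pi_*a_\theta$ has nef class.

On the blowup of $z$, with exceptional divisor $E_z$, the trace of $\pi_*a_\theta$ is at most $bL_0+(e-1-\eta x)E_z$. Thus $bL-K_S-\eta xE_z$ is pseudoeffective. Intersecting with a general complete intersection curve through $z$ gives $x\le C$. Now filter $R_j(b)$ by the powers of the ideal of $z$. Since $h^0(F_z,-jK_{F_z})\le Cj^{k-e}$, we obtain (3.5).

Next we show that, for some bounded $b$,
$$R_m(b)\ \text{ spans }\ H^0(F,-mK_F)\ \text{ over }{\bf C}(Z).\tag{3.6}$$

Let $W'$ be a log resolution of $(X_1,B)$ which contains all of ${\cal V}$ and has a morphism $h:W'\to S$. Let $\Delta$ be the positive horizontal part of the crepant transform of $(1+\eta)B$. The pair $(W',\Delta)$ is klt, and its canonical model over $S$ has generic fiber $F$. On that model $K+\Delta+(2k+1)L$ is ample, because negative extremal rays have length at most $2k$.

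A general member of this class gives a ${\bf Q}$-form $\omega'$ with
$${\rm div}_{W'}\,\omega'+\Delta+(2k+1)h^*L_0\ge0,\qquad{\rm div}_F\,\omega'=\eta T-(1+\eta)B_F.$$
Here $T\ge0$, and by Bertini we may assume that $(F,(m+1)T)$ is klt. Put $\omega_1=(\omega^{1+\eta}/\omega')^{1/\eta}$. Then ${\rm div}_F\,\omega_1=-T$, and by (3.4), $\omega_1$ is $b_1$-admissible for a bounded integer $b_1$.

Blow up $W'$ so that $Q=(m+1)\,{\rm div}\,\omega_1$ has normal crossings, and set
$${\cal L}=-mK_{W'}+\lceil Q\rceil+(e+1)h^*L_0\ \sim_{\bf Q}\ K_{W'}+(\lceil Q\rceil-Q)+(e+1)h^*L.$$
By Kollár's vanishing theorem [K2, 10.19], $H^i(S,h_*{\cal L}(-iL))=0$ for $i>0$. So $h_*{\cal L}$ is globally generated. Its sections lie in $R_m(b)$ for a bounded $b$. Its generic stalk contains $H^0(F,-mK_F)$, because $(F,(m+1)T)$ is klt. This proves (3.6).

**Step 5: The model $V$.** Choose a basis $s_0,\dots,s_q$ of $H^0(F,-mK_F)$ inside $R_m(b)$. Let $V_0\subset S\times{\bf P}^q$ be the resulting birational image of $X_1$, and put $H_0=L+{\cal O}(1)$. The products of the $s_i$ with $H^0(S,L_0)$ lie in $R_m(b+1)$, so (3.5) bounds $H_0^k$. Thus the fibration $V_0\to S$, whose generic fiber is $F$, is bounded.

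Take a bounded log resolution $V\to V_0$, with a very ample $H\preceq CH_0$. Take a bounded reduced divisor $\Sigma\supset L_0$ on $S$ such that the following hold over $S\setminus\Sigma$:

- $V_0$ is flat with klt fibers, and $mK_{V_0}$ is Cartier;
- the exceptional divisors of $V\to V_0$ are horizontal;
- the coordinates of ${\bf P}^q$ correspond to bounded sections $s_i^0$ generating $-mK_{V_0}$.

Then $s_i=g's_i^0$ for some $g'\in{\bf C}(Z)$. Put $\mu_\Gamma=\min_i{\rm ord}_{v_\Gamma}s_i^0$. If $\Gamma\not\subset\Sigma$, then
$$\mu_\Gamma=m\big(1-A_{V_0}(v_\Gamma)\big)\le0.$$
By inversion of adjunction, equality holds only if $v_\Gamma$ is the divisor of $V_0$ above $\Gamma$.

Let $K^h$ be the horizontal part of $K_{V/V_0}$. It has normal crossings and coefficients at least $\varepsilon-1$, so
$$A_V(v)+v(K^h)\ge\varepsilon A_V(v).\tag{3.7}$$
On $V$, the $s_i^0$ generate the sheaf of $-mK_V+mK^h$ up to a bounded vertical divisor over $\Sigma$. By (3.7), $\mu_\Gamma\le Cv_\Gamma(\Sigma)$ for $\Gamma\subset\Sigma$.

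Admissibility of the $s_i$ now gives ${\rm div}\,g'\ge-C\Sigma$. So $g'$ has bounded degree, and we add its support to $\Sigma$. For $\Gamma\not\subset\Sigma$, admissibility then forces $\mu_\Gamma=0$. Hence every prime divisor $v$ of $V$, outside a set of bounded total degree, belongs to ${\cal V}$ and has $v(L_0)=0$.

For sufficiently divisible $j$, let $\varphi=\omega^{-j}/s_0^{j/m}$. Multiplying this pencil by the $(j/m)$-th power of the system defining $H_0$ gives a birational linear system in $R_{2j}(b+1)$. By (3.5),
$$\big(\varphi^*{\cal O}(1)+(j/m)H_0\big)^k\le Cj^k.$$
Hence $\varphi^*{\cal O}(1)\cdot H^{k-1}\le Cj$. It follows that the positive and negative parts of ${\rm div}_V\,\omega$ have bounded degree. By (3.4) and the lower bound on $\tau$, we get $\deg\beta'_V\le C$.

**Step 6: The lower bound for ${\mathfrak a}$.** Let $B^h$ be the closure in $V$ of the pullback of $B_F$. By Step 5 it has bounded degree, and
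$$-{\rm div}_V\,\omega\le B^h-K^h+\Phi_1,$$
where $\Phi_1$ is the pullback of an effective divisor of bounded degree on $S$.

Fix an integer $n\ge2(1+\eta)/(\varepsilon\eta)$, and let $J$ be the multiplier ideal of $nB^h$. It satisfies
$$v(nB^h)-A_V(v)\le v(J)\le v(nB^h).$$
It is bounded, since $J(K_V+CH)$ is globally generated by (2.2) and Nadel vanishing [L, §9].

The function $A_V(v)+v(K^h)-(1+\eta)v(J)/n$ is nonnegative for horizontal $v$, because $(F,(1+\eta)B_F)$ is klt. A bounded log resolution of $J$ and $K^h$ shows that it is everywhere at least $-v(\Phi_2)$, for a bounded effective divisor $\Phi_2$ on $S$. Together with (3.7), this gives
$$a_\omega(v)\ge\Big(\frac{\varepsilon\eta}{1+\eta}-\frac1n\Big)A_V(v)-v(\Phi_1+\Phi_2).$$
Since ${\mathfrak a}(v)\ge a_\omega(v)-b_0v(L_0)$, we find from (2.2) that ${\mathfrak a}(v)\ge A_V(v)/n-CA_S(w)$. By (3.3), $A_S(w)\le C{\mathfrak a}(v)$. So ${\mathfrak a}\ge A_V/C$, and (3.2) is proved. □

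**Corollary 3.2.** *Suppose that (2.3) holds. Then there are a bounded model $X$ and an effective class $\alpha$ on it, of bounded degree, such that*
$$\pm K_X\preceq\alpha,\qquad(f^n)^*\alpha\preceq4t^n\alpha\quad(n\ge0).\tag{3.8}$$
*The bounds depend only on $k$ and $\Lambda$.*

*Proof.* Apply Proposition 3.1 to $\beta=0$ and $2M$. We get $V$, a bounded integer $q$, and a function ${\mathfrak a}$ of class $2M$ with ${\mathfrak a}\ge1$ and $A_V\le q{\mathfrak a}/4$.

For any model $X$, the b-divisor $F_X=M_X-M$ is effective. Let $J$ be the multiplier ideal on $V$ of a general member of $|2qM|_{\bf Q}$. As in Step 6, it is bounded, and
$$2q\,v(F_V)-A_V(v)\le v(J)\le2q\,v(F_V).$$
Let $X\to V$ be a bounded log resolution of $J$. Since $F_V=F_X+(F_V)_X$, we have
$$2v(F_X)\le2v(F_V)-v(J)/q\le{\mathfrak a}(v)/4.$$

Put $\alpha=K_X+2M_X$. For $Y\to X$ carrying $M$, the traces of ${\mathfrak a}$ are effective and satisfy $D_Y=D_X+K_{Y/X}-2F_X$. If $x$ is the coefficient of $D_Y$ along an exceptional divisor, then $x\ge1-(1+x)/4$. Thus $x\ge3/5$, and $(1+x)/4\le x$. It follows that $2F_X\le D_Y$, so $D_X\le2D_Y$. That is,
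$$\alpha\preceq2(K_Y+2M).$$
Apply $\sigma^n$, use the ramification formula, and push forward to $X$. This gives $(f^n)^*\alpha\preceq2(K_X+2t^nM_X)$. Since $K_X+M_X\succeq0$, both parts of (3.8) follow. □

**§4. Rational mappings: no decreasing sequences.** We first separate two kinds of behavior.

**Proposition 4.1.** *Given $k$ and $\Lambda$, there is $C$ with the following property. Let $(K,\sigma)$ be a rationally connected system with $\lambda_1<t\le\Lambda$ and $t$ rational. Suppose it has no invariant fibration as in Lemma 2.2. Then on a bounded model $X$ one of the following holds.*

*(i) $d_1^{(n)}\le Ct^n$ for all $n$.*

*(ii) There is a $\sigma$-stable subfield $K_0$, the algebraic closure in $K$ of a field generated by $e<k$ independent functions of degree at most $C$. There is also a reduced divisor $D$ of degree at most $C$ such that $v\mapsto v\circ\sigma$ maps the set*
$${\cal U}=\{\text{prime divisors of $X$ which are trivial on $K_0$ and not contained in $D$}\}$$
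*into itself.*

*Proof.* Take $X$ and $\alpha$ from Corollary 3.2. The group ${\rm Pic}\,X$ is free of bounded rank $r$. The ramification divisor $R\sim K_X-f^*K_X$ is effective and contains every contracted divisor. By (3.8), the divisors $R_j=(f^*)^jR$ satisfy $R_j\preceq C\alpha$ for $j\le r+1$.

Suppose some components of these divisors have linearly dependent classes. Then they satisfy a relation with bounded integer coefficients. For $k\ge2$ this holds because their Gram matrix for the positive definite form $2(x\cdot H^{k-1})^2-H^k\,(x^2\cdot H^{k-2})$ is a bounded integer matrix; for $k=1$ it is clear. Such a relation is the divisor of a nonconstant function whose polar divisor is $\preceq c_*\alpha$, with $c_*$ bounded.

Let $K(c)$ be the algebraic closure in $K$ of the field generated by the functions with polar divisor $\preceq c\alpha$. Then $\sigma K(c)\subset K(4tc)$. By counting transcendence degrees, we find a bounded $c\ge c_*$ with $K(c)=K(4tc)$. So $K_0=K(c)$ is $\sigma$-stable.

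Suppose $K_0=K$. Choose $k$ independent functions with polar divisors $\preceq c\alpha$, and let $L$ be the pullback of ${\cal O}(1,\dots,1)$ under the resulting map to $({\bf P}^1)^k$. Then $L^k\ge1$ and $L\preceq CH$, so (2.1) gives $H\preceq CL$. Pushing forward, we get $H\preceq C\alpha$. Now (i) follows from (3.8).

Suppose $K_0\ne K$. Call a divisor *horizontal* if its valuation is trivial on $K_0$. Let $D_j$ be the union of the horizontal components of $R_0,\dots,R_j$. By the choice of $c$, the components of $D_{r+1}$ have independent classes. So $D_j=D_{j+1}$ for some $j\le r$, and we put $D=D_j$. A divisor in ${\cal U}$ is not in $R$, so it maps, unramified, onto a horizontal prime divisor. If its image were in $D$, it would itself lie in $D_{j+1}=D$. □

**Case 1: Bounded degree.** For untwisted maps, the next lemma is the Noetherian argument of [BC] and [X]. For twisted maps we use the Ritt–Raudenbush basis theorem [Co, Chapter 3]: every perfect difference ideal in finitely many difference variables over ${\bf Q}$ is the perfect closure of a finite set.

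**Lemma 4.2.** *Let $f_i$ be systems on bounded models with $d_1^{(n)}(f_i)\le Ct_i^n$ for all $n$, where $t_i\to\lambda$. Then $\lambda_1(f_i)\le\lambda$ for infinitely many $i$.*

*Proof.* The $f_i$ are given by homogeneous polynomials of bounded degree. Passing to a subsequence, we may assume that this degree is fixed and that the varieties lie in one affine chart of a Hilbert scheme over ${\bf Q}$. Let $y_i$ be the tuple consisting of the Hilbert coordinates and the coefficients of the polynomials.

The formulas for $f_i^n$ are obtained by composing conjugates of these polynomials. Hence
$$d_1^{(n)}(f_i)=\delta_n(y_i,\sigma_iy_i,\dots,\sigma_i^ny_i),$$
where $\delta_n$ is the degree of the moving part of the composite formulas. This function is defined on the open set where the variety is smooth and irreducible and the formulas do not vanish identically on it. It is constructible over ${\bf Q}$. It can only drop under specialization, since a fixed divisor specializes into the fixed divisor.

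Let $(y,\sigma)$ be the ultraproduct of the $(y_i,\sigma_i)$ along a nonprincipal ultrafilter. By constructibility, $\delta_n(y,\dots,\sigma^ny)\le C\lambda^n$ for every $n$.

The difference polynomials over ${\bf Q}$ vanishing at $y$ form a perfect ideal, as do those vanishing at any $y_i$. A finite basis of the first ideal vanishes at $y_i$ for almost all $i$. For such an $i$, the whole ideal vanishes at $y_i$. Thus $(y_i,\dots,\sigma_i^ny_i)$ is a specialization of $(y,\dots,\sigma^ny)$ for all $n$ at once, and $d_1^{(n)}(f_i)\le C\lambda^n$. □

**Case 2: No contracted divisors in ${\cal U}$.** The next lemma is a twisted form of the spectral gap of Dang and Favre [DaF]. The use of valuations to deduce algebraicity from such a gap comes from [FJ] and [DaF]; here we also need a height bound. In these two lemmas $k\ge2$, $\lambda=\lambda_1$, and the constants in $O(\cdot)$ may depend on the system.

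**Lemma 4.3.** *Suppose $\sqrt{\lambda_2}<\rho<\lambda$. Then $d_1^{(n)}=O(\lambda^n)$. Moreover, for every b-divisor $Z$ and every model $X'$, the class of $(\sigma^{n+1}Z-\lambda\sigma^nZ)_{X'}$ is $O(\rho^n)$.*

*Proof.* Put $c_n(Z)=(\sigma^nZ\cdot H^{k-1})/d_1^{(n)}$. We may assume that $X'$ dominates $X$. Let $H'$ be ample on $X'$, and choose $c'_n$ so that $T_n=\sigma^nZ-c'_n\sigma^nH$ has $H'$-degree zero. Writing $Z$ as a difference of nef classes, we see that $c'_n=O(1)$ and $T_n^2\cdot H'^{k-2}=O(\rho^{2n})$.

By the Hodge index theorem and the Cauchy–Schwarz inequality, $T_n\cdot E\cdot H'^{k-2}=O(\rho^n)$ for every class $E$ on $X'$. This pairing is nondegenerate, so $(T_n)_{X'}=O(\rho^n)$. Taking $H$-degrees to compare $c'_n$ with $c_n(Z)$, we get
$$(\sigma^nZ)_{X'}=c_n(Z)\,(\sigma^nH)_{X'}+O(\rho^n).\tag{4.1}$$

If $X'$ is high enough, then $\sigma T\cdot H^{k-1}$ depends only on the class of $T_{X'}$. Applying this functional to (4.1) gives $c_{n+1}(Z)=c_n(Z)+O((\rho/\lambda)^n)$. So $c_n(Z)$ converges at this rate to some $c(Z)$. In particular, $d_1^{(n+1)}/d_1^{(n)}=c_n(\sigma H)$ converges at this rate. Its limit must be $\lambda$, so $d_1^{(n)}=O(\lambda^n)$ and $c(\sigma Z)=\lambda c(Z)$. Now apply (4.1) to $\sigma Z-\lambda Z$. □

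**Lemma 4.4.** *There is a finite set ${\cal E}(k,\Lambda)$ of algebraic numbers with the following property. Suppose that a nonresonant system satisfies Proposition 4.1(ii), and that $e=0$ or $\lambda_1(K_0)<\lambda$. Then $\lambda\in{\cal E}$.*

*Proof.* Take a bounded model $X'\to X$ on which the $e$ functions define a morphism to $({\bf P}^1)^e$. Let $L$ be the pullback of ${\cal O}(1,\dots,1)$. Let $v_1,\dots,v_s$ be the horizontal prime divisors of $X'$ which are not in ${\cal U}$; their number is bounded.

The group ${\cal Z}$ of b-divisors with coefficient zero along ${\cal U}$ is $\sigma$-stable. So $\sigma$ acts on two finitely generated groups of bounded rank:
$${\rm Cl}={\bf Z}^{({\cal U})}/(\text{principal divisors}),\qquad U=\{\varphi\in K^*:{\rm div}\,\varphi\in{\cal Z}\}/K_0^*.$$
The first is a quotient of ${\rm Pic}\,X$, and the second is embedded in ${\bf Z}^s$ by the $v_i$. Orbits in both groups are $O(d_1^{(n)})$, so both spectral radii are at most $\lambda$. If either equals $\lambda$, then $\lambda$ is the spectral radius of an integer matrix of bounded size. Only finitely many such numbers are less than $\Lambda$.

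Otherwise choose $\rho<\lambda$ larger than $\sqrt{\lambda_2}$ and than both spectral radii. Let $\chi$ be the characteristic polynomial of $\sigma$ on ${\rm Cl}\otimes{\bf Q}$. Then $\chi(\lambda)\ne0$, and $\chi(\sigma)H$ is ${\bf Q}$-linearly equivalent to some $Z\in{\cal Z}$. Put $Z'=\sigma Z-\lambda Z$.

Let $X''\to X'$ be a model containing the prime divisors underlying the $v_i\circ\sigma$. On $X''$, numerical and linear equivalence agree. So a real combination of horizontal divisors outside ${\cal U}$ is trivial modulo vertical classes exactly when it comes from $U\otimes{\bf R}$. By Lemma 4.3, there are $u_n\in U\otimes{\bf R}$ such that
$$v(\sigma^nZ')=v(u_n)+O(\rho^n)$$
for every horizontal prime divisor $v$ of $X''$. Using this for both $v_i$ and $v_i\circ\sigma$, we get $u_{n+1}=\sigma u_n+O(\rho^n)$. Hence $u_n=O(\rho^n)$, and there are constants $\gamma_i$ with
$$v_i(\sigma^nZ)=\gamma_i\lambda^n+O(\rho^n).\tag{4.2}$$

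The number $\sigma^nZ\cdot H^{k-e-1}L^e$ is a fixed linear combination of the $v_i(\sigma^nZ)$. By Lemma 4.3, it also equals $\chi(\lambda)\,\sigma^nH\cdot H^{k-e-1}L^e+O(\rho^n)$. This has growth rate $\lambda$, by Lemma 2.1. So some $\gamma_i$ is nonzero, and we put $v=v_i$.

After scaling, $Z$ is a difference of very ample divisors on some model. So there is a finite set $\Psi\subset K^*$ such that every valuation $w$ satisfies $w(Z)=w(\psi)$ for some $\psi\in\Psi$. Fix $n\ge1$. For any $\psi_0,\dots,\psi_k\in\Psi$, the $k+1$ functions $\sigma^{jn}\psi_j$ have degree $O(\lambda^{kn})$. By counting sections, they satisfy a nonzero polynomial relation of degree $O(\lambda^{k^2n})$.

Two monomials in this relation must have the same value under $v\circ\sigma^m$. Choosing the $\psi_j$ appropriately, we obtain for each $m$ an equation
$$\sum_{j=0}^kp_j\,v(\sigma^{m+jn}Z)=0,$$
where the $p_j$ are integers, not all zero, of size $O(\lambda^{k^2n})$ uniformly in $m$. One vector $(p_j)$ occurs for infinitely many $m$. By (4.2), it satisfies $\sum p_j\lambda^{jn}=0$.

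Taking $n=1$ shows that $\lambda$ is algebraic of degree at most $k$. Letting $n\to\infty$ shows that its logarithmic Weil height is at most $k^2\log\Lambda$. There are only finitely many such numbers. □

*Proof of Theorem 1.1.* We prove the theorem for all nonresonant rationally connected systems, by induction on $k$. For $k=1$, $\lambda_1$ is an integer. Suppose that $k\ge2$ and that $\lambda_1(f_i)$ decreases strictly to $\lambda$. Choose rational numbers $t_i>\lambda_1(f_i)$ with $t_i\to\lambda$, and let $\Lambda=\sup t_i$.

The base of any invariant fibration is rationally connected. By Lemma 2.1, a base or fiber with the same $\lambda_1$ as $f_i$ is nonresonant. So by induction only finitely many $f_i$ have a fibration as in Lemma 2.2. Likewise, only finitely many satisfy Proposition 4.1(ii) with $e>0$ and $\lambda_1(K_0)=\lambda_1(f_i)$. By Lemma 4.4, only finitely many others satisfy (ii). All the remaining $f_i$ satisfy (i), and this contradicts Lemma 4.2. □

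*Proof of Theorem 1.2.* For a birational map of a threefold, $\lambda_2(f)=\lambda_1(f^{-1})$, so it suffices to treat $\lambda_1$. Let ${\cal S}$ be the set in Theorem 1.1 for $k=3$. If $f$ is resonant and $\lambda_1(f)>1$, then $\lambda_1(f^{-1})=\lambda_1(f)^2$ and $\lambda_2(f^{-1})=\lambda_1(f)$. So $f^{-1}$ is nonresonant. Thus every $\lambda_1(f)$ lies in $\{1\}\cup{\cal S}\cup\sqrt{\cal S}$, which is well ordered. □

*Proof of Theorem 1.3.* Apply Proposition 4.1. In case (ii), primitivity forces $K_0={\bf C}$, and the last assertion follows from Lemma 4.4. For $k=1$ it holds because $\lambda_1$ is an integer. □

**Examples.** The dimension must be fixed in Theorem 1.1. The companion matrix of $x^k-x-1$ has a simple dominant eigenvalue, so its monomial map is nonresonant, and these eigenvalues decrease to $1$ as $k\to\infty$. Also, "well ordered" cannot be replaced by "discrete." There are rational surface automorphisms whose dynamical degrees increase to the real root of $x^3-x-1$ [Mc], and their products with the identity of ${\bf P}^{k-2}$ are nonresonant.
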